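\documentclass[10pt,reqno]{amsart}
\usepackage[margin=8em]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Gd}{\check G}
\newcommand{\gd}{\check{\mathfrak{g}}^*}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\val}{val}

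\title{Moore--Tachikawa varieties are of finite type and have symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H\to G$ be a homomorphism of connected complex reductive groups and let $N$ be a representation of $H$. From the Coulomb branch of $(H,N)$ and the regular centraliser of the dual group $\check G$ one forms an affine scheme with a $\check G$-action, the S-dual of $(G,H,N)$. We prove that it is always a variety of finite type with symplectic singularities, and we exhibit generators of its coordinate ring. In particular, the schemes which Ginzburg and Kazhdan proposed as a solution to the Moore--Tachikawa conjecture are symplectic varieties for every semisimple group; this was known in type $A$. The same conclusion holds for the affine closure of $T^*(K/U)$, where $U$ is the unipotent radical of any parabolic subgroup of a reductive group $K$. The proof resembles W.~Liu's analysis of affine convolution algebras by means of the Bruhat order.
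\end{abstract}
\maketitle

\section*{Introduction}

This article establishes finite generation for a family of rings of invariants of non-reductive group schemes, and shows that their spectra have symplectic singularities. The main result is Theorem~\ref{theo:C}. We begin with two of its special cases, each of which has been studied for its own sake.

\subsection*{The Moore--Tachikawa conjecture}
Let $K$ be a connected semisimple group. Moore and Tachikawa~\cite{MT} conjectured that there is a two-dimensional topological field theory with values in possibly singular holomorphic symplectic varieties, in which gluing is Hamiltonian reduction by $K$. It should send the disc to the product of $K$ with a Kostant slice, and the sphere with $b$ holes to a Hamiltonian $K^b$-variety $\mathcal W^b_K$.

Let $\fc=\mathfrak k^*/\!/K$ and let $J_K\to\fc$ be the regular centraliser. Ginzburg and Kazhdan proposed the formula
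\[
\mathcal W^b_K=\Spec\,\cO(K^b\times\fc)^{J_b},\qquad J_b=\ker\big(J_K\times_\fc\cdots\times_\fc J_K\xrightarrow{\ \text{product}\ }J_K\big).
\]
These affine schemes obey the gluing law, see~\cite[\S5]{BFN19} and~\cite{Ara}. As $J_b$ is not reductive, it is not clear that they are varieties. In type $A$, Braverman, Finkelberg and Nakajima~\cite{BFN19} identified them with Coulomb branches of star-shaped quivers, which are of finite type. For the other types the question has, to our knowledge, remained open when $b\ge3$.

\begin{intro}[= Theorem~\ref{theo:MT}]
For every $K$ and every $b\ge1$, the scheme $\mathcal W^b_K$ is an irreducible variety with symplectic singularities, conical if $b\ge3$. If $K$ is simply connected, its coordinate ring is generated by the $b$ moment maps and finitely many copies of the representations $(V_{\varpi}^*)^{\otimes b}$, where $\varpi$ runs over the fundamental weights.
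\end{intro}

\subsection*{Parabolic base affine spaces}
Let $K$ be connected reductive and let $U$ be the unipotent radical of a parabolic subgroup. For a Borel subgroup, the ring $\cO(T^*(K/U))$ is finitely generated~\cite{GR}, and its spectrum has symplectic singularities~\cite{Gan1}, as Ginzburg and Kazhdan had conjectured. For arbitrary parabolic subgroups of $\mathrm{GL}_n$ and $\mathrm{SL}_n$, finite generation was obtained in~\cite{GW}, again through a comparison with Coulomb branches.

\begin{intro}[= Theorem~\ref{theo:par}]
For every $K$ and every parabolic subgroup, the ring $\cO(T^*(K/U))$ is finitely generated and its spectrum has symplectic singularities.
\end{intro}

\subsection*{S-duals}
Let $\varphi:H\to G$ be a homomorphism of connected reductive groups and let $N$ be a representation of $H$. The regular centraliser of $\Gd$ acts on the Coulomb branch $M$ of $(H,N)$. We consider the ring
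\[
R=\{f\in\cO(\Gd\times M)\;;\;f(gj,m)=f(g,jm)\ \text{for all $j$ in the regular centraliser}\},
\]
whose precise definition is given in \S\ref{ssec:X}. For $H\subset G$, its spectrum is the model of the S-dual of $T^*(G\times^HN)$ in terms of regular centralisers; see~\cite{BZSV,Nak} for S-duality and~\cite{Gin} for this model. Theorems~A and~B are the cases where $N=0$ and $\varphi$ is, respectively, the diagonal $H\to H^b$ and the graph of the inclusion of a Levi subgroup.

\begin{intro}[= Theorems~\ref{theo:gen} and~\ref{theo:sing}]\label{theo:C}
For all $(G,H,\varphi,N)$, the ring $R$ is finitely generated and $\Spec R$ has symplectic singularities.
\end{intro}

Our method resembles Liu's proof~\cite[\S\S6--8]{Liu} that a degenerate double affine Hecke algebra is dense in a convolution algebra with cuspidal coefficients. Liu passes to torus fixed points and filters the convolution algebra by the Bruhat order. The graded pieces have rank one, and the product of two of them is onto when the lengths add. Consequently a few prescribed elements generate everything. Our argument is similar, with the intersection complexes of the affine Grassmannian as coefficients. The graded pieces become spaces of sections of line bundles, and they multiply surjectively along each facet of a hyperplane arrangement.

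\subsection*{Related works}
For $G=1$, Theorem~\ref{theo:C} concerns the Coulomb branch itself. It is then due to Braverman--Finkelberg--Nakajima~\cite{BFN18} for finite generation and to Bellamy~\cite{Bel} for the singularities. The filtration of the Coulomb branch which we start from is that of~\cite[\S6]{BFN18}, and the action of the regular centraliser on it was put forward by Teleman~\cite{Tel}.

The closest work is Ginzburg's~\cite{Gin}. It describes the duals of many Hamiltonian varieties, among them $T^*(G/H)$, and proves their normality; it also obtains symplectic singularities for the duals of representations. The smooth open part of $\mathcal W^b_K$ is studied in~\cite{Bie,CM}. We do not use the theorems on singularities of~\cite{Bel,Gan1,Gin}.

Two limitations should be stated. We take the above formula as the definition of $R$, and refer to~\cite{BFN19,Gin} for its comparison with the definition by ring objects on the affine Grassmannian. In positive genus, Theorem~A shows that the values of the Moore--Tachikawa theory are of finite type, since they are reductions by reductive groups, but we do not prove that they are reduced.

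\subsection*{Organisation of the article}
In \S\ref{sec:rappel} we recall the results that we use and define $R$. The strategy is explained in \S\ref{sec:strat}. In \S\ref{sec:eigen} we determine the eigenfunctions of the regular centraliser. These are the graded pieces of the filtration of \S\ref{sec:filt}, where finite generation is proved. The singularities are treated in \S\ref{sec:sing}. Theorems~A and~B are deduced in \S\ref{sec:appl}, and \S\ref{sec:ex} contains an example.

\section*{Convention and notation}
Schemes and cohomology are taken over $\C$. A normal variety has \emph{symplectic singularities}~\cite{Bea} if its smooth locus carries a symplectic form which extends to a regular form on a resolution. Such a variety is Gorenstein with rational singularities, and it has finitely many symplectic leaves~\cite{Kal}.

We fix maximal tori $T\subset H$ and $T_G\subset G$ with $\varphi(T)\subset T_G$. Their Lie algebras are $\ft,\ft_G$, the Weyl groups are $W,W_G$, and $\fc=\ft/W$, $\fc_G=\ft_G/W_G$. We put $\Lambda=X_*(T)$ and write $\Lambda^+$ for the dominant coweights, with the dominance order. The stabiliser of $\lambda$ in $W$ is $W_\lambda$. The images under $\varphi$ of $h\in\ft$ and $\lambda\in\Lambda$ are again written $h$ and $\lambda$. We denote by $V_\lambda$ the irreducible representation of $\Gd$ with extremal weight $\lambda$, and by $v^+\in V_\lambda$ a highest weight vector. For $H_O=H(\C[\![t]\!])$, the orbits on the affine Grassmannian $\Gr_H$ are written $\Gr_H^\lambda$.

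\section{Regular centralisers and Coulomb branches revisited}\label{sec:rappel}

\subsection{The regular centraliser}\label{ssec:J}
Let $\check B=\check T_G\check U$ be a Borel subgroup of $\Gd$ and let $\check U^-$ be the opposite unipotent group. We regard $\ft_G$ as a subspace of $\gd$. Choose $e\in\gd$ vanishing on $\check{\mathfrak b}$ and restricting to a non-degenerate character of $\check{\mathfrak u}^-$, and put $\xi(h)=e+h\in\check{\mathfrak u}^\perp$.

By Kostant~\cite{Kos}, there are a section $\kappa:\fc_G\to\gd_\reg$ and a morphism $n:\ft_G\to\check U^-$ such that $\kappa(h)=n(h)\cdot\xi(h)$. The stabiliser of $\kappa$ is a smooth commutative group scheme $J_G\subset\Gd\times\fc_G$ of relative dimension $\operatorname{rk}G$. The map $(g,s)\mapsto g\cdot\kappa(s)$ is a $J_G$-torsor over $\gd_\reg$.

The stabiliser of $\xi(h)$ lies in $\check B$. Hence each $\lambda\in X_*(T_G)$ defines a character of $J_G\times_{\fc_G}\ft_G$,
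\[
\chi^\lambda(j,h)=\lambda\big(n(h)^{-1}j\,n(h)\big),\qquad\text{and}\qquad \chi^\lambda(j,h)=\chi^{w^{-1}\lambda}(j,w^{-1}h)\quad(w\in W_G).
\]

\subsection{Equivariant cohomology of the affine Grassmannian}\label{ssec:satake}
We use the following results of~\cite{BFM,BF,YZ}. There is an isomorphism of Hopf algebras $\rH^{G_O}_*(\Gr_G)\cong\cO(J_G)$, under which the $T_G$-equivariant class of the fixed point $\lambda$ is $\chi^\lambda$. If $\IC_V$ is the perverse sheaf attached to a representation $V$ of $\Gd$, then
\[
\rH^*_{G_O}(\Gr_G,\IC_V)\cong V\otimes\C[\fc_G].
\]
Here the coaction dual to the cup product with $\rH^*_{G_O}(\Gr_G)$ is the natural action of $J_G$. In particular, a class pushed forward from the fixed point $\lambda$ is an eigenvector with character $\chi^\lambda$. We also recall that, for irreducible $V$, all costalks of $\IC_V$ lie in degrees of the same parity.

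\subsection{Coulomb branches}\label{ssec:coulomb}
Let $\mathcal R\to\Gr_H$ be the space of triples of $(H,N)$, let $A=\rH^{H_O}_*(\mathcal R)$ and let $M=\Spec A$. Put
\[
r_\lambda=\prod_{\psi}\psi^{\max(0,-\psi(\lambda))}\quad(\lambda\in\Lambda),\qquad e_\lambda=\prod_{\alpha>0}\alpha^{\alpha(\lambda)}\quad(\lambda\in\Lambda^+),
\]
where $\psi$ runs over the weights of $N$ with multiplicity and $\alpha$ over the positive roots of $H$. For $\lambda\in\Lambda^+$, both polynomials are $W_\lambda$-invariant. The following statements are proved in~\cite[\S\S5--6]{BFN18}.
\begin{enumerate}[label=(C\arabic*)]
\item $A$ is a finitely generated normal domain, free over $\C[\fc]$. Localisation gives $A\otimes_{\C[\fc]}\C(\ft)=\bigoplus_{\lambda\in\Lambda}\C(\ft)z^\lambda$, so that $M$ is birational to $(\ft\times\check T)/W$. The class of the fibre of $\mathcal R$ over $\lambda$ is $r_\lambda z^\lambda\in A\otimes_{\C[\fc]}\C[\ft]$.
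\item For a finite lower set $I\subset\Lambda^+$, let $A_I\subset A$ be the homology of the part of $\mathcal R$ over $\bigcup_{\lambda\in I}\Gr_H^\lambda$. Elements of $A_I$ involve only the $z^\nu$ with $\nu\in WI$. If $\lambda$ is maximal in $I$, the coefficient of $z^\lambda$ maps $A_I$ onto $\C[\ft]^{W_\lambda}\,r_\lambda/e_\lambda$, with kernel $A_{I\setminus\{\lambda\}}$. Moreover $A_{\le\lambda}A_{\le\nu}\subset A_{\le\lambda+\nu}$.
\item The form $d\langle h,\dlog z\rangle$ on $\ft\times\check T$ extends to a symplectic form on the smooth locus $M_{\mathrm{sm}}$. The functions in $\C[\fc]$ Poisson-commute.
\end{enumerate}

\subsection{The ring $R$}\label{ssec:X}
Put $J=J_G\times_{\fc_G}\fc$. Push-forward along the graph of $\mathcal R\to\Gr_G$ defines a map $A\to A\otimes_{\C[\fc]}\cO(J)$, which becomes $z^\lambda\mapsto z^\lambda\otimes\chi^\lambda$ after localisation. Since source and target are free over $\C[\fc]$, it is an algebra homomorphism and defines an action of $J$ on $M$ over $\fc$.

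Let $X^\circ$ be the quotient of $\Gd\times M$ by the relation $(gj,m)\sim(g,jm)$. By descent along the torsor of \S\ref{ssec:J}, it exists as a scheme and is affine over $\gd_\reg\times_{\fc_G}\fc$. So $X^\circ$ is quasi-affine. The map $\Gd\times M\to X^\circ$ is smooth and surjective, hence $X^\circ$ is normal and irreducible. We define
\[
R=\cO(X^\circ),\qquad X=\Spec R.
\]
Thus $R$ is a normal domain. It contains $\C[\fc]$ and the entries of the moment map $\mu(g,m)=g\cdot\kappa(m)$, through which we view it as an $\cO(\gd)$-algebra.

Expand $f\in\cO(\Gd)\otimes A$ as $f=\sum_\lambda f_\lambda z^\lambda$ with $f_\lambda\in\cO(\Gd)\otimes\C(\ft)$. Then $f\in R$ if and only if
\begin{equation}\label{eq:eigen}
f_\lambda(gj,h)=\chi^\lambda(j,h)\,f_\lambda(g,h)\qquad\text{for all }\lambda\in\Lambda .
\end{equation}
The same criterion describes $R\otimes_{\C[\fc]}\C[\ft]$ inside $\cO(\Gd)\otimes A\otimes_{\C[\fc]}\C[\ft]$, by flat base change.

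\section{Outline of the strategy}\label{sec:strat}
This section is only a guide to the proofs.
\begin{enumerate}[label=Step \arabic*.,leftmargin=4em]
\item By (C2) and~\eqref{eq:eigen}, the leading coefficient of an element of $R$ is a polynomial eigenfunction of $J$, up to a fixed factor. We identify these eigenfunctions with the sections of a line bundle on a pull-back of the Grothendieck resolution.
\item Taking invariants of $J$ is not exact, so it must be shown that every eigenfunction occurs as a leading coefficient. We construct the required elements as cohomology classes on Schubert varieties.
\item Leading coefficients multiply surjectively when the coweights lie in a common cone. There are finitely many cones, so an induction along the Bruhat order gives finite generation.
\item The symplectic form has a primitive with at most logarithmic poles along any divisor over $X$. If a residue were non-zero, the divisor would determine a cocharacter, and a function attached to this cocharacter would have a pole.
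\end{enumerate}

\section{Eigenfunctions of the regular centraliser}\label{sec:eigen}

\subsection{Extremal eigenvectors}
For $\lambda\in\Lambda$, choose $w\in W_G$ such that $w^{-1}\lambda$ is dominant for $G$, and put
\[
v_\lambda(h)=n(w^{-1}h)\,v^+\in V_\lambda\qquad(h\in\ft_G).
\]

\begin{lemm}\label{lemm:v}
The following statements hold.
\begin{enumerate}
\item The element $v_\lambda$ does not depend on $w$. It generates the $\C[\ft_G]$-module of eigenvectors of character $\chi^\lambda$ in $V_\lambda\otimes\C[\ft_G]$.
\item The restriction of $v_\lambda$ to $\ft$ is $W_\lambda$-invariant.
\item Up to a non-zero scalar, $v_\lambda$ is the push-forward of a homogeneous generator of the $T_G$-equivariant costalk of $\IC_{V_\lambda}$ at $\lambda$.
\end{enumerate}
\end{lemm}
\begin{proof}
By \S\ref{ssec:J}, $v_\lambda$ is an eigenvector of character $\chi^\lambda$. Its coefficient on $v^+$ is $1$, because $n$ takes values in $\check U^-$. For regular $h$ the centraliser is a maximal torus and the eigenspace is a line. This proves (i).

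It follows that $v_\lambda$ is invariant under the stabiliser of $\lambda$ in $W_G$. Every element of $W$ acts on $\varphi(\ft)$ as some element of $W_G$, whence (ii).

The class in (iii) is a homogeneous eigenvector. The point $\lambda$ lies in the open orbit of the support, so the non-equivariant reduction of this class spans the top intersection cohomology group and is non-zero. The class is therefore part of a basis of $V_\lambda\otimes\C[\ft_G]$. By (i) it is a unit multiple of $v_\lambda$.
\end{proof}

\subsection{The modules $E_\lambda$}
Let $E_\lambda\subset\cO(\Gd)\otimes\C[\ft]$ be the space of functions satisfying~\eqref{eq:eigen}. It contains
\[
F_\lambda=\{(g,h)\mapsto\langle\eta,g\,v_\lambda(h)\rangle\;;\;\eta\in V_\lambda^*\}.
\]

\begin{prop}\label{prop:E}
We have $E_\lambda=\cO(\gd)\cdot\C[\ft]\cdot F_\lambda$. Consequently $E_\lambda^{W_\lambda}=\cO(\gd)\cdot\C[\ft]^{W_\lambda}\cdot F_\lambda$.
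\end{prop}
\begin{proof}
Take $w$ as above and consider
\[
Y=\Gd\times^{\check B}\{(\zeta,h)\in\check{\mathfrak u}^\perp\times\ft\;;\;\zeta|_{\check{\ft}_G}=w^{-1}h\}.
\]
This variety is smooth over $\ft$ with irreducible fibres, and its fibre over $0$ is the Springer resolution $\widetilde{\mathcal N}$. Let $\mathcal L$ be the line bundle whose sections transform under $\check B$ by the dominant weight $w^{-1}\lambda$. Let $Y_\reg$ be the open set where $\zeta$ is regular. The map $(g,h)\mapsto[g\,n(w^{-1}h),\xi(w^{-1}h),h]$ identifies $Y_\reg$ with the quotient of $\Gd\times\ft$ by the regular centraliser. Hence $E_\lambda=\Gamma(Y_\reg,\mathcal L)$.

\emph{Step 1. Sections over $Y_\reg$ extend to $Y$.} Every fibre of $Y\to\ft$ meets $Y_\reg$. A prime divisor in the complement of $Y_\reg$ must therefore dominate $\ft$, and it suffices to extend sections over a dense open subset $\ft'\subset\ft$.

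Choose $\ft'$ such that the stabiliser of $w^{-1}h$ in $\Gd$ is the same Levi subgroup $\check L$ for all $h\in\ft'$. Then
\[
Y|_{\ft'}\cong\big(\Gd\times^{\check L}\widetilde{\mathcal N}_{\check L}\big)\times\ft'.
\]
A root of $G$ which vanishes on $w^{-1}\ft$ vanishes on $w^{-1}\lambda$. So $w^{-1}\lambda$ is a character of $\check L$, and $\mathcal L$ is pulled back from $\Gd/\check L$. The nilpotent cone of $\check L$ is normal and its non-regular part has codimension at least $2$. A section on the regular part thus extends to $(\Gd\times^{\check L}\mathcal N_{\check L})\times\ft'$, and we pull it back to $Y|_{\ft'}$.

\emph{Step 2. Generation.} By Broer's theorem~\cite{Bro}, the restriction of $\mathcal L$ to $\widetilde{\mathcal N}$ has no higher cohomology, and its sections are generated over $\cO(\gd)$ by those coming from $\Gd/\check B$. The cohomology groups $\rH^i(Y,\mathcal L)$ are $\C[\ft]$-modules graded by dilation and bounded below. The graded Nakayama lemma now shows that they vanish for $i>0$, and that $\Gamma(Y,\mathcal L)$ is generated over $\cO(\gd)\otimes\C[\ft]$ by the sections from $\Gd/\check B$. These form $F_\lambda$.

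The last assertion follows by averaging over $W_\lambda$, in view of Lemma~\ref{lemm:v}(ii).
\end{proof}

\subsection{Products}
The kernels of the roots of $H$, of the roots of $G$ and of the weights of $N$ cut the dominant chamber of $\Lambda\otimes\mathbf R$ into finitely many closed rational polyhedral cones. We call them simply the \emph{cones}.

\begin{prop}\label{prop:prod}
If $\lambda,\nu\in\Lambda^+$ lie in a common cone, then $r_\lambda r_\nu=r_{\lambda+\nu}$, $e_\lambda e_\nu=e_{\lambda+\nu}$, and the multiplication map
\[
E_\lambda^{W_\lambda}\otimes E_\nu^{W_\nu}\longrightarrow E_{\lambda+\nu}^{W_{\lambda+\nu}}
\]
is surjective.
\end{prop}
\begin{proof}
The two identities are immediate. A single $w\in W_G$ makes both $\lambda$ and $\nu$ dominant for $G$. The surjectivity of the Cartan product then gives $F_\lambda F_\nu=F_{\lambda+\nu}$. By Proposition~\ref{prop:E}, it remains to see that $\C[\ft]^{W_\lambda}\otimes\C[\ft]^{W_\nu}\to\C[\ft]^{W_{\lambda+\nu}}$ is onto.

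Let $P_\lambda,P_\nu\subset H$ be the standard parabolic subgroups attached to $\lambda$ and $\nu$, so that $P_\lambda\cap P_\nu=P_{\lambda+\nu}$. The map in question is the restriction
\[
\C[\ft]^{W_\lambda}\otimes_{\C[\fc]}\C[\ft]^{W_\nu}=\rH^*_{P_\lambda}(H/P_\nu)\longrightarrow\rH^*_{P_\lambda}(P_\lambda/P_{\lambda+\nu}).
\]
It is surjective because $P_\lambda/P_{\lambda+\nu}$ is a closed union of Schubert cells of $H/P_\nu$.
\end{proof}

\section{Filtration by the Bruhat order}\label{sec:filt}

\subsection{Leading terms}
For a finite lower set $I\subset\Lambda^+$, put $R_I=R\cap(\cO(\Gd)\otimes A_I)$. If $\lambda$ is maximal in $I$, then (C2) and~\eqref{eq:eigen} yield an exact sequence
\begin{equation}\label{eq:lt}
0\longrightarrow R_{I\setminus\{\lambda\}}\longrightarrow R_I\xrightarrow{\ \lt_\lambda\ }E_\lambda^{W_\lambda},\qquad \lt_\lambda(f)=\frac{e_\lambda}{r_\lambda}f_\lambda .
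\end{equation}
The map $\lt_\lambda$ is linear over $\cO(\gd)$ and $\C[\fc]$.

An element of $R_{\le\lambda}$ involves only monomials $z^{\lambda'}$ with $\lambda'\le\lambda$. Hence, when $\lambda$ and $\nu$ lie in a common cone,
\begin{equation}\label{eq:mult}
\lt_{\lambda+\nu}(ff')=\lt_\lambda(f)\lt_\nu(f')\qquad(f\in R_{\le\lambda},\ f'\in R_{\le\nu}).
\end{equation}

\begin{prop}\label{prop:theta}
For $\lambda\in\Lambda^+$, $p\in\C[\ft]^{W_\lambda}$ and $\eta\in V_\lambda^*$, there is an element $\vartheta_\lambda(p,\eta)\in R_{\le\lambda}$, linear in $\eta$, such that
\[
\lt_\lambda\vartheta_\lambda(p,\eta)=p(h)\,\langle\eta,g\,v_\lambda(h)\rangle.
\]
In particular, the last map in~\eqref{eq:lt} is surjective.
\end{prop}
\begin{proof}
Let $Z$ be the closure of $\Gr_H^\lambda$. Let $\mathcal A$ be the direct image on $Z$ of the renormalised dualising complex of $\mathcal R|_Z$, as in~\cite[\S2]{BFN19}, so that $\rH^*_{H_O}(Z,\mathcal A)=A_{\le\lambda}$. Over each orbit, $\mathcal R$ is a vector bundle. The $!$-restriction of $\mathcal A$ to an orbit is therefore an even shift of the constant sheaf.

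Let $\gamma:Z\to Z\times\Gr_G$ be the graph of the map induced by $\varphi$, and set
\[
\mathcal K=\gamma^!(\mathcal A\boxtimes\IC_{V_\lambda}).
\]

\emph{Step 1. Lifting from the open orbit.} The map $\gamma$ embeds each orbit $\Gr_H^\nu$ in the smooth variety $\Gr_H^\nu\times\Gr_G^\nu$. By \S\ref{ssec:satake}, the $!$-restrictions of $\mathcal K$ to the orbits have constant cohomology sheaves, all in degrees of one parity. The orbits have only even equivariant cohomology. So the long exact sequences of the stratification break into short ones, and the restriction
\[
\rH^*_{H_O}(Z,\mathcal K)\longrightarrow\rH^*_{H_O}(\Gr_H^\lambda,\mathcal K)
\]
is surjective. The orbit $\Gr_H^\lambda$ maps into the open orbit of the support of $\IC_{V_\lambda}$. Thus $\mathcal K$ is a shifted constant sheaf on it, and the target is $\C[\ft]^{W_\lambda}$. Choose a class $x$ lifting $p$.

\emph{Step 2. Invariance.} Adjunction and the K\"unneth formula give
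\[
\gamma_*x\in\rH^*_{H_O}(Z\times\Gr_G,\mathcal A\boxtimes\IC_{V_\lambda})=V_\lambda\otimes A_{\le\lambda}.
\]
The fixed points of $T$ on $Z$ are the finitely many $\nu\in\Lambda$ lying in $Z$. After tensoring with $\C(\ft)$, the class $x$ is a sum of classes supported at these points. Hence $\gamma_*x=\sum_\nu y_\nu z^\nu$, where $y_\nu\in V_\lambda\otimes\C(\ft)$ comes from the costalk of $\IC_{V_\lambda}$ at $\nu$. By \S\ref{ssec:satake}, $y_\nu$ is an eigenvector of character $\chi^\nu$. The function $\langle\eta,g\cdot\gamma_*x\rangle$ therefore satisfies~\eqref{eq:eigen} and belongs to $R_{\le\lambda}$.

\emph{Step 3. The leading coefficient.} The Euler class of the tangent space of $\Gr_H^\lambda$ at $\lambda$ is $e_\lambda$. So the component of $x$ at $\lambda$ is $p/e_\lambda$ times a generator of the costalk of $\mathcal K$. By (C1) and Lemma~\ref{lemm:v}(iii), $\gamma_*$ sends this generator to a non-zero scalar multiple of $v_\lambda\,r_\lambda z^\lambda$. Rescaling $\langle\eta,g\cdot\gamma_*x\rangle$ gives the required element.

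The final assertion follows from Proposition~\ref{prop:E}.
\end{proof}

\subsection{Generators}
By Gordan's lemma, there is a finite set $\mathcal B\subset\Lambda^+$ which contains generators of the monoid of lattice points of each cone. For $\lambda\in\mathcal B$, choose a finite set $\mathcal P_\lambda$ of homogeneous generators of the $\C[\fc]$-module $\C[\ft]^{W_\lambda}$.

\begin{theo}\label{theo:gen}
The algebra $R$ is generated by $\C[\fc]$, the entries of $\mu$, and the elements $\vartheta_\lambda(p,\eta)$ with $\lambda\in\mathcal B$, $p\in\mathcal P_\lambda$ and $\eta\in V_\lambda^*$. In particular, it is finitely generated.
\end{theo}
\begin{proof}
Let $R'$ be the subalgebra generated by these elements. We first check that
\begin{equation}\label{eq:onto}
\lt_\lambda(R'\cap R_{\le\lambda})=E_\lambda^{W_\lambda}\qquad\text{for all }\lambda\in\Lambda^+.
\end{equation}
For $\lambda\in\mathcal B\cup\{0\}$, this follows from Propositions~\ref{prop:E} and~\ref{prop:theta}. Any other $\lambda$ is a sum of elements of $\mathcal B$ lying in one cone, and we apply~\eqref{eq:mult} and Proposition~\ref{prop:prod}.

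We now prove $R_I\subset R'$ by induction on the cardinality of the finite lower set $I$. The case $I=\emptyset$ is trivial. Let $\lambda$ be maximal in $I$ and let $f\in R_I$. By~\eqref{eq:onto}, some $f'\in R'\cap R_{\le\lambda}$ has the same leading term as $f$. By~\eqref{eq:lt} we have $f-f'\in R_{I\setminus\{\lambda\}}\subset R'$. Since $R$ is the union of the $R_I$, the theorem follows.
\end{proof}

\begin{coro}\label{coro:open}
$X$ is a normal variety, and $X^\circ$ is an open subset whose complement has codimension at least $2$.
\end{coro}
\begin{proof}
Since $X^\circ$ is quasi-affine, it is open in $X$. Suppose that the complement contains a prime divisor $D$. The divisorial ideal $\Gamma(X,\cO(D))$ is strictly larger than $R$, yet its elements are regular on $X^\circ$. This contradicts $R=\cO(X^\circ)$.
\end{proof}

\section{Singularities}\label{sec:sing}

\subsection{The symplectic form}
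On $\Gd\times\ft\times\check T$, consider the $W$-invariant $1$-form
\[
\theta=\langle\kappa(h),g^{-1}dg\rangle+\langle h,\dlog z\rangle.
\]
By (C1), it is a rational form on $\Gd\times M$. We need two identities.

For $w\in W_G$, put $h_w=w^{-1}h$ and $g_w=g\,n(h_w)$. From $\kappa(h)=n(h_w)\cdot\xi(h_w)$ we get
\begin{equation}\label{eq:form1}
\langle\kappa(h),g^{-1}dg\rangle=\langle\xi(h_w),g_w^{-1}dg_w\rangle+\beta_w,
\end{equation}
where $\beta_w=-\langle\xi(h_w),n(h_w)^{-1}dn(h_w)\rangle$ is a polynomial form in $h$. Next, let $g_w=kb$ with $b\in\check B$, and let $\bar b$ be the image of $b$ in $\check T_G$. As $\xi(h_w)$ vanishes on $\check{\mathfrak u}$,
\begin{equation}\label{eq:form2}
\langle\xi(h_w),g_w^{-1}dg_w\rangle=\langle b\cdot\xi(h_w),k^{-1}dk\rangle+\langle h_w,\dlog\bar b\rangle .
\end{equation}

\begin{prop}\label{prop:form}
The form $\theta$ descends to a rational form on $X$, and $d\theta$ is a symplectic form on the smooth locus of $X$.
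\end{prop}
\begin{proof}
Let $j$ be a variable point of the regular centraliser and put $b=n(h)^{-1}j\,n(h)$. This element of $\check B$ fixes $\xi(h)$. By~\eqref{eq:form1} and~\eqref{eq:form2} with $w=1$, replacing $g$ by $gj$ adds $\langle h,\dlog\bar b\rangle$ to $\theta$. Replacing $m$ by $jm$ multiplies $z^\lambda$ by $\lambda(\bar b)$, and so adds the same term. Hence $\theta$ descends.

The form $d\langle\kappa,g^{-1}dg\rangle$ is symplectic on $\Gd\times\fc_G$, which is the Whittaker reduction of $T^*\Gd$, and the functions on $\fc_G$ Poisson-commute there. Embed $\Gd\times M_{\mathrm{sm}}$ in the symplectic variety $(\Gd\times\fc_G)\times M_{\mathrm{sm}}$ by the graph of $M\to\fc_G$. By (C3), the image is cut out by $\operatorname{rk}G$ commuting functions with independent differentials. It is thus coisotropic, and the restricted form $d\theta$ has a kernel of dimension $\operatorname{rk}G$ at every point.

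The fibres of $\Gd\times M_{\mathrm{sm}}\to X^\circ_{\mathrm{sm}}$ have that dimension. So $d\theta$ descends to a non-degenerate form on $X^\circ_{\mathrm{sm}}$. By Corollary~\ref{coro:open}, it extends to a symplectic form on the smooth locus of $X$.
\end{proof}

\subsection{Extension to a resolution}

\begin{theo}\label{theo:sing}
The form $\theta$ is regular on every resolution of $X$. Consequently $X$ has symplectic singularities.
\end{theo}
\begin{proof}
Let $\mathsf O_0\supset R$ be the local ring of a prime divisor on a resolution. We must show that $\theta$ is regular over $\mathsf O_0$.

\emph{Step 1. Choice of coordinates.} Over a finite extension $\mathsf F$ of $\C(X)$, the generic point of $X$ lifts to a point $(g,h,z)$ of $\Gd\times\ft\times\check T$. Let $\mathsf O\subset\mathsf F$ be a discrete valuation ring above $\mathsf O_0$, with valuation $\val$, uniformiser $t$ and residue field $\mathsf k$. A pole of a differential form survives any finite ramified covering, so it is enough to prove that $\theta$ is regular over $\mathsf O$.

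Since $\C[\ft]$ is integral over $\C[\fc]\subset R$, we have $h\in\ft(\mathsf O)$. Hence every element of $R\otimes_{\C[\fc]}\C[\ft]$ takes its value in $\mathsf O$. Let $\bar h\in\Lambda\otimes\mathsf k$ be the reduction of $h$.

\emph{Step 2. The pole is at most logarithmic.} Let $w\in W_G$. By the Iwasawa decomposition, $g_w=kb$ with $k\in\Gd(\mathsf O)$ and $b\in\check B(\mathsf F)$. The element $b\cdot\xi(h_w)=k^{-1}\cdot\mu$ lies in $\gd(\mathsf O)$, because the entries of $\mu$ belong to $R$. Define $\nu_w\in X^*(T)$ by
\[
\nu_w(\lambda)=\val\big((w^{-1}\lambda)(\bar b)\,z^\lambda\big)\qquad(\lambda\in\Lambda).
\]
Formulas~\eqref{eq:form1} and~\eqref{eq:form2} show that
\[
\theta=\nu_w(h)\,\frac{dt}{t}+(\text{a regular form}).
\]
Thus $\theta$ has at most a logarithmic pole, with residue $\varrho=\nu_w(\bar h)\in\mathsf k$. The residue is intrinsic to $\theta$, so this formula for $\varrho$ holds \emph{for every} $w$.

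\emph{Step 3. The residue vanishes.} Suppose that $\varrho\neq0$. Choose a $\Q$-linear map $\ell:\mathsf k\to\Q$ with $\ell(\varrho)<0$, and put $\lambda=(1\otimes\ell)(\bar h)$. After multiplying $\ell$ by a positive integer, we have $\lambda\in\Lambda$. By construction,
\begin{equation}\label{eq:ell}
\psi(\lambda)=\ell\big(\psi(\bar h)\big)\qquad\text{for every }\psi\in X^*(T).
\end{equation}
In particular $\psi(h)$ is a unit whenever $\psi(\lambda)\ne0$. Hence $r_\lambda(h)$ is a unit.

Now choose $w$ such that $w^{-1}\lambda$ is dominant for $G$, and take $k$ and $b$ as in Step~2. By (C1) and~\eqref{eq:eigen}, the coordinates of the vector
\[
r_\lambda(h)\,z^\lambda\,g\,v_\lambda(h)=r_\lambda(h)\,z^\lambda\,(w^{-1}\lambda)(\bar b)\;k\,v^+
\]
are values of elements of $R\otimes_{\C[\fc]}\C[\ft]$, so they lie in $\mathsf O$. One coordinate of $kv^+$ is a unit. Therefore $\nu_w(\lambda)\ge0$. On the other hand, \eqref{eq:ell} gives $\nu_w(\lambda)=\ell(\varrho)<0$, a contradiction.

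So $\varrho=0$ and $\theta$ is regular. Then $d\theta$ is regular too, and we conclude by Proposition~\ref{prop:form}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Moore--Tachikawa varieties}
Let $K=\check H$ be semisimple, and let $2\rho$ be the sum of the positive roots of $H$. In this subsection $V_\lambda$ denotes a representation of $K$.

\begin{theo}\label{theo:MT}
For $b\ge1$, the scheme $\mathcal W^b_K$ is an irreducible variety with symplectic singularities. Its coordinate ring is graded, and it is generated by
\begin{enumerate}
\item the entries of the $b$ moment maps, in degree $2$;
\item one copy of $(V_\lambda^*)^{\otimes b}$ in degree $(b-2)\langle2\rho,\lambda\rangle+2\deg p$, for each $\lambda$ in the Hilbert basis of $\Lambda^+$ and each $p\in\mathcal P_\lambda$.
\end{enumerate}
The symplectic form has degree $2$. In particular $\mathcal W^b_K$ is conical for $b\ge3$.
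\end{theo}
\begin{proof}
Take $G=H^b$, the diagonal homomorphism, and $N=0$. Then $M=J_K$, and $J$ is the $b$-fold fibre power of $J_K$, acting on $M$ through the product map. Hence $X^\circ=(K^b\times\fc)/J_b$ and $X=\mathcal W^b_K$. The dominant chamber is the only maximal cone, and $\C[\fc]$ is generated by the invariants of any one moment map. Theorems~\ref{theo:gen} and~\ref{theo:sing} therefore give all the statements except those on degrees.

View $2\rho$ as a cocharacter of $K$, embedded diagonally in $K^b$, and let $u\in\C^\times$ act by
\[
(g,h,z)\longmapsto(g\cdot(2\rho)(u),\,u^2h,\,z).
\]
We have $\kappa(u^2h)=u^2\,(2\rho)(u)^{-1}\cdot\kappa(h)$ and $n(u^2h)=(2\rho)(u)^{-1}n(h)(2\rho)(u)$. So this action preserves $R$ and its filtration, and $\mu$ and $\theta$ have degree $2$. Each of the $b$ factors of $g\,v_\lambda(h)$ has degree $\langle2\rho,\lambda\rangle$, while $e_\lambda$ has degree $2\langle2\rho,\lambda\rangle$. Replacing $\vartheta_\lambda(p,\eta)$ by its homogeneous component of the degree in (ii) does not change its leading term, and the proof of Theorem~\ref{theo:gen} uses nothing else.
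\end{proof}

\begin{rema}
By~\cite{Kal}, $\mathcal W^b_K$ has finitely many symplectic leaves. This is the geometric condition behind the expectation that the genus zero chiral algebras of class $\mathcal S$ constructed in~\cite{Ara} are quasi-lisse.
\end{rema}

\subsection{Parabolic base affine spaces}

\begin{theo}\label{theo:par}
Let $P$ be a parabolic subgroup of a connected reductive group $K$, with unipotent radical $U$. Then $\cO(T^*(K/U))$ is finitely generated and its spectrum has symplectic singularities.
\end{theo}
\begin{proof}
Write $K=\check G_1$, and write the Levi quotient of $P$ as $\check H$ for a Levi subgroup $H\subset G_1$. Put $J_1=J_{G_1}\times_{\fc_{G_1}}\fc$, and let $j\mapsto\bar j$ be the natural homomorphism $J_1\to J_H$. By a theorem of Gannon~\cite{Gan2}, which extends one of Ginzburg--Kazhdan,
\[
\cO(T^*(K/U))\cong\cO(K\times\check H\times\fc)^{J_1},
\]
where $j$ acts by right multiplication by $(j,\bar j)$.

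Take $G=G_1\times H$, the graph homomorphism, and $N=0$. Then $M=J_H$, and $R$ is the ring of invariants of $J_1$ in the same algebra, for the action by $(j,\bar j^{-1})$. A suitable Chevalley involution of $\check H$ acts by $-1$ on the Kostant slice, and hence by inversion on $J_H$. Applied to the second factor, it exchanges the two actions. The result now follows from Theorems~\ref{theo:gen} and~\ref{theo:sing}.
\end{proof}

\section{Example: $K=\mathrm{SL}_2$}\label{sec:ex}
We illustrate Theorem~\ref{theo:MT}. Let $x,y$ be the standard basis of $\C^2$. We have
\[
\kappa(h)=\begin{pmatrix}0&1\\h^2&0\end{pmatrix},\qquad v_{\pm\varpi}(h)=x\pm hy,\qquad e_\varpi=2h,\qquad\mathcal P_\varpi=\{1,h\}.
\]
On the locus $z=1$, which meets every equivalence class, the vector of generators attached to $p$ is
\[
\vartheta_\varpi(p)=(g_1\otimes\cdots\otimes g_b)\;\frac{p(h)\,(x+hy)^{\otimes b}-p(-h)\,(x-hy)^{\otimes b}}{2h}\in(\C^2)^{\otimes b}.
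\]
Since $\kappa(h)v_{\pm\varpi}=\pm h\,v_{\pm\varpi}$, we obtain $\vartheta_\varpi(h)$ by applying the first moment map to $\vartheta_\varpi(1)$. So the moment maps and $\vartheta_\varpi(1)$ define a closed embedding
\[
\mathcal W^b_{\mathrm{SL}_2}\hookrightarrow(\mathfrak{sl}_2)^b\times(\C^2)^{\otimes b},
\]
in which the last factor has degree $b-2$.

For $b=2$, the tensor $\vartheta_\varpi(1)$ is the translate of $x\otimes y+y\otimes x$. It is the group coordinate on $T^*\mathrm{SL}_2$. For $b=3$, it is the translate of
\[
x\otimes x\otimes y+x\otimes y\otimes x+y\otimes x\otimes x+h^2\,y\otimes y\otimes y ,
\]
and it gives the eight linear coordinates on the known variety $\mathcal W^3_{\mathrm{SL}_2}=\C^2\otimes\C^2\otimes\C^2$ of~\cite{MT}.

\end{document}
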